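\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb{C}}}
\newcommand{\R}{{\mathbb{R}}}
\newcommand{\eps}{{\varepsilon}}
\newcommand{\lsm}{\lesssim}
\newcommand{\cube}{{\square}}
\newcommand{\qtq}[1]{\quad\text{#1}\quad}
\DeclareMathOperator{\tr}{tr}
\let\Im=\undefined\DeclareMathOperator{\Im}{Im}

\title[The critical norm for NLS on general domains]{The critical norm for the focusing intercritical NLS on general domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the focusing NLS with a mass-supercritical, energy-subcritical power. The equation is posed on $\R^d$, outside an arbitrary smooth compact obstacle, or in a smooth bounded domain; the two-dimensional quintic equation is treated on $\R^2$ only. We prove that the kinetic energy at any one time is bounded by an exponential of the scale-invariant Lebesgue norm $L^{p_c}$ at that same time. We also prove that every solution that blows up at a finite time $T$ obeys $\|u(t)\|_{L^{p_c}}\gtrsim|\log(T-t)|^{1/p_c}$ and $\|u(t)\|_{\dot H^{s_c}}\gtrsim|\log(T-t)|^{1/2}$. These are the rates of self-similar blowup. No symmetry, spatial decay, or convexity of the obstacle is assumed.
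\end{abstract}
\maketitle

\section{Introduction}
This paper concerns the Dirichlet problem for the focusing nonlinear Schr\"odinger equation
\begin{equation}\label{nls}
iu_t+\Delta u=-|u|^\alpha u,\qquad u|_{\partial\Omega}=0 .
\end{equation}
Here $d\geq1$ and $\Omega$ is either $\R^d$ or a domain in $\R^d$ with smooth compact boundary. When $(d,\alpha)=(2,4)$ we allow only $\Omega=\R^2$. Functions on $\Omega$ are extended by zero to $\R^d$.

For $R>0$, the rescaling
\begin{equation}\label{scaling}
u(t,x)\mapsto R^{2/\alpha}u(R^2t,Rx)
\end{equation}
produces a solution on $R^{-1}\Omega$. It preserves the norms of $\dot H^{s_c}(\R^d)\subset L^{p_c}(\R^d)$, where
$$
s_c:=\tfrac d2-\tfrac2\alpha\qtq{and}p_c:=\tfrac{d\alpha}2 .
$$
We always assume that $0<s_c<1$.

\begin{defn}[Solution]
A \emph{regular solution} on an interval $I$ is a function in $C(I;H^2\cap H^1_0(\Omega))\cap C^1(I;L^2(\Omega))$ that satisfies \eqref{nls}. A \emph{solution} on $I$ is a function that is a $C_tH^1_0$ limit of regular solutions on each compact subinterval of $I$. It \emph{blows up at time $T$} if $T=\sup I<\infty$ and $\|\nabla u(t)\|_{L^2}$ is unbounded as $t\uparrow T$.
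\end{defn}

Solutions conserve the mass and the energy
$$
M(u):=\int|u|^2\,dx,\qquad E(u):=\int\tfrac12|\nabla u|^2-\tfrac1{\alpha+2}|u|^{\alpha+2}\,dx .
$$
By continuous dependence and persistence of regularity, the definition covers every $H^1$ solution on $\R^d$; see \cite{Kato} and \cite[Chapters 4 and 5]{Caz}. It also covers the strong solutions of \cite{KVZ}, where $d=3$, $\alpha=2$, and the obstacle is strictly convex. There one uses the stability lemma of \cite{KVZ}, and regularity persists by the Strichartz estimate for difference quotients in time, as in \cite{Kato}. In both settings, a maximal solution with $\sup I<\infty$ blows up. For other domains our results are a priori estimates, and we do not discuss existence.

Let us describe what is known, beginning with the cubic equation in three dimensions. Let $Q$ be the ground state of $\Delta Q-Q+Q^3=0$ and suppose $M(u)E(u)<M(Q)E(Q)$. If $\|\nabla u\|_{L^2}\|u\|_{L^2}<\|\nabla Q\|_{L^2}\|Q\|_{L^2}$, then $u$ scatters. This is due to Duyckaerts, Holmer, and Roudenko \cite{DHR} on $\R^3$, and to Killip, Visan, and Zhang \cite{KVZ} outside a strictly convex obstacle. If the opposite inequality holds on $\R^3$, then $u$ blows up. For data of finite variance this follows from the virial argument of Glassey \cite{Glassey}. For general data it was proved recently by Yang \cite{Yang}, and Liu and Yang \cite{LY} extended his theorem to $d\geq2$ and $s_c\leq\frac12$.

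The authors of \cite{KVZ} point to two difficulties on the blowup side of their problem. The obstacle contributes a term of the wrong sign to the virial identity, and too little is known about the structure of blowup even on $\R^3$. Landoulsi \cite{Lan} has since obtained blowup outside certain convex obstacles, for $\alpha\geq4$ or under symmetry assumptions.

A basic question about the structure of blowup is whether the critical norm must diverge. For the Navier--Stokes equations, this is the theorem of Escauriaza, Seregin, and \v Sver\'ak \cite{ESS}. Merle and Rapha\"el \cite{MR} proved that a \emph{radial} solution on $\R^d$, $d\geq3$, that blows up at time $T$ satisfies $\|u(t)\|_{L^{p_c}}\geq|\log(T-t)|^{c}$ for some $c>0$. Their work leaves open both the correct exponent and the non-radial case; the latter is raised, for example, in \cite{HR}. Our main result settles both questions, with or without a boundary. In its statement, $R_\Omega>0$ is a length determined by $\partial\Omega$ and defined in Section~\ref{S:prelim}. For $\Omega=\R^d$ it is infinite.

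\begin{thm}[Growth of the critical norm]\label{T:main}
Let $u$ be a solution on $I$. Then for every $t\in I$,
\begin{equation}\label{apriori}
\|\nabla u(t)\|_{L^2}^2\leq C\bigl(E(u)_++|I|^{s_c-1}+R_\Omega^{2s_c-2}\bigr)\exp\bigl(C\|u(t)\|_{L^{p_c}}^{p_c}\bigr).
\end{equation}
The same holds with $\|u(t)\|_{\dot H^{s_c}}^2$ in place of $\|u(t)\|_{L^{p_c}}^{p_c}$. If $u$ blows up at time $T$, then
\begin{equation}\label{rates}
\liminf_{t\uparrow T}\frac{\|u(t)\|_{L^{p_c}}}{|\log(T-t)|^{1/p_c}}\geq c\qtq{and}
\liminf_{t\uparrow T}\frac{\|u(t)\|_{\dot H^{s_c}}}{|\log(T-t)|^{1/2}}\geq c .
\end{equation}
The constants $c,C>0$ depend only on $d$ and $\alpha$.
\end{thm}

Li \cite{Li} showed that a suitable self-similar profile gives rise to $H^1(\R^d)$ solutions for which both ratios in \eqref{rates} remain bounded. Such profiles exist for small $s_c$ by \cite{BMR} and for the three-dimensional cubic equation by \cite{DS}. In these cases, therefore, neither exponent can be improved.

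The estimate \eqref{apriori} applies to global solutions too. For example, it shows that a global solution on $\R^d$ with $E(u)\leq0$ vanishes. Any proof of \eqref{apriori} must therefore contain a substitute for Glassey's argument in the whole range $0<s_c<1$.

We will deduce Theorem~\ref{T:main} from a regularity criterion that involves one time and one scale. For an exponent $q>p_c/2$, let
$$
\mathcal E(f,R):=R^{-d}\int\min\bigl\{|R^{2/\alpha}f|^2,\ |R^{2/\alpha}f|^{2q}\bigr\}\,dx .
$$
This measures the part of $\|f\|_{L^{p_c}}^{p_c}$ that comes from amplitudes near $R^{-2/\alpha}$.

\begin{thm}[Regularity criterion]\label{T:eps}
There exist $q>p_c/2$ and $\eps_0>0$, depending only on $d$ and $\alpha$, with the following property. Let $u$ be a solution on $I$, let $t_0\in I$, and let $0<R\leq\min\{R_\Omega,\frac12|I|^{1/2}\}$ be finite. If
$$
R^{2-2s_c}E(u)\leq\eps_0\qtq{and}\mathcal E(u(t_0),R)\leq\eps_0,
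$$
then $R^{2-2s_c}\|\nabla u(t)\|_{L^2}^2\leq1$ for all $t\in I$ with $|t-t_0|\leq R^2$.
\end{thm}

The virial inequality behind this criterion also shows that the threshold in \cite{KVZ} is sharp for global existence, as was expected there.

\begin{prop}\label{P:threshold}
Let $d=3$, $\alpha=2$, and $0<\eta<1$. There is $m=m(\eta,\Omega)>0$ such that $|I|\leq1$ for every solution on $I$ that satisfies $M(u)\leq m$ and, at some time,
$$
M(u)E(u)\leq(1-\eta)M(Q)E(Q),\qquad\|\nabla u\|_{L^2}\|u\|_{L^2}>\|\nabla Q\|_{L^2}\|Q\|_{L^2}.
$$
\end{prop}

This applies to concentrated, truncated copies of $(1+\eps)Q$ for any small $\eps>0$. Some restriction on the mass is necessary. Radial functions outside a ball obey $\|u\|_{L^4}^4\lsm\|u\|_{L^2}^3\|\nabla u\|_{L^2}$, so all radial solutions there are global, including those of negative energy.

The proofs use only the conservation laws and the virial identity. No dispersive estimate is needed, which is why trapping obstacles and bounded domains are allowed. From \cite{MR} we take the strategy of running a virial argument backward from a time close to $T$, extracting a contribution at each scale, and summing. Without symmetry, a fixed truncation of $|x|^2$ fails, because the solution may concentrate where the truncation takes place. Yang \cite{Yang} introduced a weight that depends on the marginals of the mass density. In Section~\ref{S:half} we localize his construction in order to treat $s_c=\frac12$.

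Marginals cannot detect concentration when $s_c>\frac12$; see \cite[Remark 3.3]{LY}. Our principal new ingredient, in Section~\ref{S:tree}, is a different weight that works for all $s_c\neq\frac12$. It maximizes an affine function of the mass density over a family of multiscale weights. The maximum is then convex in the density, so the time dependence of the weight contributes with a favorable sign. A volume estimate for sections of convex functions shows that, at most points of concentration, the maximizer resembles $-|x|^2/2$ in at least $d-\lfloor2s_c\rfloor$ directions. This suffices because $d-\lfloor2s_c\rfloor>4/\alpha$.

\section{Preliminaries}\label{S:prelim}

\subsection{Notation and useful lemmas}
The constants $c$ and $C$, and those implicit in $\lsm$ and $\sim$, depend only on $d$ and $\alpha$ unless other dependence is displayed. We write
$$
\rho:=|u|^2,\quad K:=\int|\nabla u|^2,\quad P:=\int|u|^{\alpha+2},\quad N:=K+P,\quad\beta:=\tfrac{2\alpha}{\alpha+2},
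$$
and $\rho(S):=\int_S\rho$. Inequalities between symmetric matrices are meant in the sense of quadratic forms.

Let $d_\Omega$ be the distance to $\partial\Omega$, and let $\partial_\nu$ be the derivative along the normal pointing into $\Omega$. We call $\Omega$ \emph{normalized} if normal coordinates are valid on the collar $\{x\in\overline\Omega:d_\Omega\leq1\}$ and the second and third derivatives of $d_\Omega$ are bounded by $1$ there. We choose $R_\Omega$ so that $R^{-1}\Omega$ is normalized for all $R\leq R_\Omega$. Through Section~\ref{S:half}, $\Omega$ is normalized and $u$ is a nonzero regular solution. Integration along normals gives
\begin{equation}\label{collar}
\rho(\{d_\Omega\leq h\})\lsm h^2K\qtq{for}0<h\leq1 .
\end{equation}

Set $k:=0$ if $s_c\leq\frac12$ and $k:=1$ otherwise. Then $k<2s_c$, that is,
\begin{equation}\label{super}
\alpha(d-k)>4 .
\end{equation}
If $s_c\neq\frac12$, we fix $\gamma$, $\gamma'$, and $\sigma>0$ with
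$$
2s_c<\gamma<\gamma'<k+1\leq d\qtq{and}(1+\sigma)\gamma'<d .
$$
If $s_c=\frac12$, we take $\sigma=1$. We also fix $q$ with $p_c<2q\leq\alpha+2$. When $s_c=\frac12$ we have $d\geq2$ and $p_c=\frac{2d}{d-1}$, and we require in addition that $q<2$ if $d\geq3$ and $q<3$ if $d=2$.

Let $\zeta:=c\langle x\rangle^{-d-1}$ have integral one, and put
$$
\zeta_n:=2^{nd}\zeta(2^n\cdot),\qquad\mu_n:=\zeta_n*\rho,\qquad\mu:=\mu_0 .
$$
Note that $|\nabla^i\zeta_n|\lsm_i2^{ni}\zeta_n$, and that $\mu_n(x)\sim\mu_n(y)$ when $|x-y|\lsm2^{-n}$.

Our first lemma locates the potential energy. Its proof is the pointwise argument of Hedberg \cite{Hed}. A \emph{coordinate disc} is a $(d-1)$-dimensional ball orthogonal to one of the axes.

\begin{lem}[Concentration set]\label{L:core}
Let $0<\delta,\ell_*<1$. At each time there is a set $\mathcal C$ such that
$$
\int_{\R^d\setminus\mathcal C}|u|^{\alpha+2}\lsm\delta K+C(\ell_*)\int\mu^{1+\alpha/2},
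$$
and every $x\in\mathcal C$ has a radius $\ell\leq\ell_*$ with $\rho(B(x,\ell))\gtrsim\delta^{2/\alpha}\ell^{2s_c}$. If $d\geq2$, the integral of $\rho$ over each coordinate disc with center $x$ and radius $\ell$ is $\gtrsim\delta^{2/\alpha}\ell^{2s_c-1}$.
\end{lem}

\begin{proof}
Let $\mathcal M$ be the sum of the maximal functions of $|\nabla u|$ over balls and, if $d\geq2$, over coordinate discs. Then $\int\mathcal M^2\lsm K$. For almost every $x$, the average of $|u|$ over any such ball or disc with center $x$ and radius $\ell$ is at least $|u(x)|-C_0\ell\mathcal M(x)$. Define $\ell(x)$ by $\ell(x)^2|u(x)|^\alpha=\delta$, and let $\mathcal C$ consist of those $x$ for which
$$
\ell(x)\leq\ell_*\qtq{and}2C_0\ell(x)\mathcal M(x)\leq|u(x)| .
$$
On $\mathcal C$ the averages of $\rho$ at radius $\ell(x)$ are at least $\frac14|u(x)|^2$, which gives the lower bounds. Where the second condition fails, $|u|^{\alpha+2}\lsm\delta\mathcal M^2$. Where only the first fails, averaging over $B(x,\ell_*)$ gives $|u|^2\lsm\ell_*^{-d}\mu$.
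\end{proof}

\subsection{The virial identity and the coarse-grained mass}
For real $\phi\in W^{2,\infty}(\Omega)$, the function $\int\phi\rho$ is $C^2$ in time. Its first derivative is $2\Im\int\bar u\nabla u\cdot\nabla\phi$, and its second is $-2\Im\int u_t(2\nabla\phi\cdot\nabla\bar u+\bar u\Delta\phi)$. Substituting the equation and integrating by parts gives the virial identity
\begin{equation}\label{virial}
\partial_t^2\int\phi\rho=V(\phi)+2\int_{\partial\Omega}\partial_\nu\phi\,|\partial_\nu u|^2,
\end{equation}
where
$$
V(\phi):=\int_\Omega4\nabla^2\phi(\nabla u,\nabla\bar u)-\beta|u|^{\alpha+2}\Delta\phi-\Delta\phi\,\Delta\rho .
$$
Both $\rho$ and $\nabla\rho$ vanish on $\partial\Omega$, so $\rho\in W^{2,1}(\R^d)$.

Fix a convex function $F\in C^2(0,\infty)$ that equals $s^q$ for $0\leq s\leq1$ and is affine for $s\geq2$. Then
$$
F(s)\sim sF'(s)\sim\min\{s,s^q\}\qtq{and}F'(s)+sF''(s)\lsm1 .
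$$
Define
$$
Y:=\sum_{n\geq0}2^{-(2+\sigma)n}\int_{\R^d}F(\mu_n)\qtq{and}\Gamma(x):=\sum_{n\geq0}2^{-(1+\sigma)n}F'(\mu_n(x)).
$$
The quantity $Y$ replaces the mass, which will be very large after rescaling. Jensen's inequality gives
\begin{equation}\label{jensen}
Y\lsm\int F(\rho)\lsm\mathcal E(u,1)\leq M(u).
\end{equation}
Moreover $F(\|\mu\|_\infty)\lsm Y$. Hence, when $Y$ is small,
\begin{equation}\label{small}
\|\mu\|_\infty\lsm Y^{1/q}\qtq{and}\int\mu^{1+\alpha/2}\leq\int\mu^q\leq Y .
\end{equation}

The next lemma deals with the boundary. We modify $Y$ near $\partial\Omega$ in two ways, so that the boundary term takes either sign. Landoulsi \cite{Lan} modified the variance for a similar purpose.

\begin{lem}\label{L:Y}
There are $C^2$ functions $Y^\pm(t)\sim Y(t)$ such that
$$
|\partial_tY^\pm|\lsm(YK)^{1/2}\qtq{and}\pm\partial_t^2Y^\pm\geq c\int_{\partial\Omega}\Gamma|\partial_\nu u|^2-CN .
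$$
\end{lem}

\begin{proof}
Fix $\vartheta\in C_c^\infty(-1,1)$ with $\vartheta(0)=0$ and $\vartheta'(0)=1$, and let $C_0$ be a large constant. For $n\geq0$ set
$$
w:=e^{\pm C_0\vartheta(2^nd_\Omega)},\qquad m:=\zeta_n*(w\rho)\sim\mu_n,\qquad Z_n:=\int F(m).
$$
If $\Omega=\R^d$, then $w:=1$. Let $\chi$ be the indicator of $\{d_\Omega\leq2^{-n}\}$, and put $G:=|\nabla u|+2^n\chi|u|$ and $e:=\zeta_n*G^2$. By \eqref{collar}, $\int e=\int G^2\lsm K$. By Cauchy--Schwarz,
$$
2^{-n}|m_t|+|\nabla m|+\zeta_n*|\nabla\rho|\lsm(me)^{1/2}.
$$
Since $sF'(s)^2\lsm F(s)$, it follows that $|Z_n'|\lsm2^n(Z_nK)^{1/2}$.

The second derivative $Z_n''$ is the sum of $\int F''(m)m_t^2=O(4^nK)$ and the right side of \eqref{virial} with $\phi=w\,(\zeta_n*F'(m))$. This weight obeys
$$
|\nabla^2\phi|\lsm4^n\qtq{and}|\nabla\Delta\phi|\lsm8^n\chi+4^n\zeta_n*\bigl(F''(m)|\nabla m|\bigr).
$$
Therefore
$$
\Bigl|\int\Delta\phi\,\Delta\rho\Bigr|\leq\int|\nabla\Delta\phi||\nabla\rho|\lsm4^n\int G^2+4^n\int F''(m)me\lsm4^nK,
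$$
and so $|V(\phi)|\lsm4^nN$. On $\partial\Omega$ we have $\partial_\nu\phi=(\pm C_0+O(1))2^n\zeta_n*F'(m)$, where $O(1)$ does not depend on $C_0$. Taking $C_0$ large gives $2^nF'(\mu_n)\lsm\pm\partial_\nu\phi\lsm2^n$. The lemma follows with $Y^\pm:=\sum_n2^{-(2+\sigma)n}Z_n$.
\end{proof}

\subsection{Coercivity of the energy}

\begin{lem}\label{L:persist}
If $\eps$ is sufficiently small and $K(s)+Y(s)\leq\eps$ for some $s\in I$, then $K(t)+Y(t)\lsm\eps$ for all $t\in I$ with $|t-s|\leq2$.
\end{lem}

\begin{proof}
We have $E(u)\leq\eps$. Sobolev embedding on unit cubes gives $P\lsm\int\mu^{1+\alpha/2}+K^{1+\alpha/2}$. As long as $K+Y$ stays below a small constant, energy conservation and \eqref{small} therefore give $K\lsm\eps+Y$. Lemma~\ref{L:Y} then gives $|\partial_tY^+|\lsm\eps+Y^+$. We conclude by Gronwall's inequality and continuity.
\end{proof}

\section{An adapted virial inequality}

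This section states the main estimate of the paper and reduces it to the construction of weights. On an interval $[0,\tau]$ we write $\varpi(t):=\min\{t,\tau-t\}$.

\begin{prop}[Adapted virial inequality]\label{P:virial}
For each $\delta>0$ there are $\eps(\delta)>0$ and $C(\delta)$ such that, if $Y\leq\eps(\delta)$ on $[0,\tau]$, then
$$
\int_0^\tau\varpi\,\bigl[\beta(d-k)P-4K-\delta N\bigr]\,dt\leq\bigl(\delta+C(\delta)\tau^2\bigr)\sup_{[0,\tau]}Y .
$$
\end{prop}

It suffices to prove this for small $\delta$, and with $C\delta$ in place of $\delta$.

\begin{lem}\label{L:reduce}
Let $\Psi:[0,\tau]\to\R$, and let $\{b^t:0\leq t\leq\tau\}$ be bounded in $W^{2,\infty}(\R^d)$. Suppose that for all $s,t\in[0,\tau]$,
\begin{gather}
\Psi(s)\geq\Psi(t)+\int b^t\,[\rho(s)-\rho(t)],\label{W1}\\
0\leq\Psi(t)\leq\delta Y(t),\qtq{and}|\nabla b^t|\leq\delta\Gamma(t)\ \text{ on }\partial\Omega.\label{W2}
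\end{gather}
If $X$ is measurable and $V(b^t)\geq X(t)$ at each time $t$, then
$$
\int_0^\tau\varpi\,[X-C\delta N]\,dt\leq C\delta\sup_{[0,\tau]}Y .
$$
\end{lem}

\begin{proof}
Let $Z:=\Psi+C_0\delta Y^+$. By \eqref{W1}, $Z$ is the supremum over $t$ of the functions
$$
Z^t(s):=\Psi(t)+\int b^t\,[\rho(s)-\rho(t)]+C_0\delta Y^+(s),
$$
and $Z^t(t)=Z(t)$. These functions have uniformly bounded second derivatives. Thus $Z$ is the sum of a convex function and a quadratic polynomial, and $Z''$ is a measure with nonnegative singular part. At almost every $t$ its density is at least $(Z^t)''(t)$. If $C_0$ is large, then \eqref{virial}, \eqref{W2}, and Lemma~\ref{L:Y} give $(Z^t)''(t)\geq X(t)-C\delta N(t)$. Finally, $\int\varpi Z''=Z(0)-2Z(\tau/2)+Z(\tau)\lsm\delta\sup Y$.
\end{proof}

\section{Construction of the weights when $s_c\neq\frac12$}\label{S:tree}

We first solve a variational problem in a single cube. We then repeat it along a sparse random sequence of scales.

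\subsection{A single cube}
Let $\cube_0:=(-\frac12,\frac12)^d$, and fix an integer $D$ with $D(k+1-\gamma)\geq2d+5$. The proof below uses the Moreau envelope \cite{Mor} and Caffarelli's centered sections \cite{Caf}. The competitor $\max\{f,\text{affine}\}$ is familiar from variational problems with a convexity constraint; see \cite{MRZ} and the argument of Caffarelli and Lions described there.

\begin{lem}\label{L:cube}
Let $\eta>0$ be small, let $r:=\eta^D$, and let $A$ be a symmetric matrix with $\eta\leq A\leq1-\eta$. There is a finite family $\mathcal F(A,\eta)\subset C_c^\infty(\cube_0)$ containing $0$ whose members $v$ have the following properties.
\begin{enumerate}
\item[(a)] $|v|+|\nabla v|\leq1$, $\|v\|_{C^4}\lsm r^{-2}$, and $-C\eta\leq A+\nabla^2v\leq1+C\eta$.
\item[(b)] If $v\neq0$, then $\int v|p|^2\leq-cr^5\int_{\cube_0}|p|^2$ for every affine $p:\R^d\to\C$.
\item[(c)] Let $\nu$ be a probability measure on $\cube_0$, and suppose that $\int v\,d\nu\geq\int\tilde v\,d\nu-r^5$ for all $\tilde v\in\mathcal F(A,\eta)$. If $x\in\frac12\cube_0$ and $\nu(B(x,r))\geq r^\gamma$, then
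$$
\tr\bigl(A+\nabla^2v(x)\bigr)\leq k+d\eta .
$$
\end{enumerate}
\end{lem}

\begin{proof}
\textbf{Step 1:} The family.

For convex $f:\R^d\to\R$, the Moreau envelope $f^\flat(x):=\inf_y\{f(y)+\frac12|x-y|^2\}$ satisfies $0\leq\nabla^2f^\flat\leq1$. Let
$$
a(x):=\tfrac12Ax\cdot x,\qquad f_0(x):=\tfrac12A(1-A)^{-1}x\cdot x,\qquad\Lambda:=\eta^{-2d-2}.
$$
Then $f_0^\flat=a$, with the infimum attained at $y=(1-A)x$. We call a convex function $f\geq f_0$ \emph{admissible} if its cost $\mathcal I(f):=\Lambda\int(f-f_0)$ is at most $\eta$.

Suppose $f-f_0$ takes the value $t$ somewhere. A supporting plane of $f$ at that point, together with $\nabla^2f_0\leq\eta^{-1}$, shows that $\int(f-f_0)\gtrsim t(\eta t)^{d/2}$. Hence $f-f_0\lsm\eta^3$ for admissible $f$. Since $0\leq(f^\flat-a)(x)\leq(f-f_0)((1-A)x)$, we obtain
\begin{equation}\label{flat}
0\leq f^\flat-a\lsm\eta^3,\qquad|\nabla(f^\flat-a)|\lsm\eta^{3/2},\qquad\int(f^\flat-a)\leq\eta\,\mathcal I(f).
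\end{equation}
The middle bound follows from the first because the Hessian is bounded.

Fix $\omega\in C_c^\infty(\cube_0)$ with $0\leq\omega\leq1$ and $\omega=1$ on $\frac34\cube_0$. Let $\theta_r\geq0$ be a standard mollifier supported in $B(0,r)$. For admissible $f$, set
$$
v_f:=\omega\cdot\bigl[\theta_r*(f^\flat-a)-\mathcal I(f)-r^5\bigr].
$$
By \eqref{flat}, $A+\nabla^2v_f=(1-\omega)A+\omega\,\theta_r*\nabla^2f^\flat+O(\eta)$, and (a) follows. Property (b) follows from the last bound in \eqref{flat}, since $\sup_{\cube_0}|p|^2\sim\int\omega|p|^2$ for affine $p$. By (a), the functions $v_f$ form a precompact set in the uniform norm. We let $\mathcal F(A,\eta)$ consist of $0$ and a finite $r^5$-dense subset of this set.

We turn to (c). If $v=0$, replace it by $v_{f_0}=-r^5\omega$, which has the same Hessian at $x$. In all cases we now have $v=v_f$, and no admissible function, nor the zero weight, improves $\int v\,d\nu$ by more than $3r^5$. Comparison with the zero weight gives $-3r^5\leq(C\eta^3-\mathcal I(f))\int\omega\,d\nu$. As $\int\omega\,d\nu\geq r^\gamma$, it follows that $\mathcal I(f)\leq\eta/2$.

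\textbf{Step 2:} A centered section.

Among affine functions $\pi$ with $\pi(x)=f^\flat(x)+16dr^2$, choose one that minimizes $\int(\pi-f^\flat)_+$. This integral is a finite, convex, coercive function of the slope. Its gradient vanishes at the minimum, which means that $x$ is the barycenter of the convex set $S:=\{f^\flat<\pi\}$. By Minkowski's theorem on barycenters,
\begin{equation}\label{bary}
x+z\in S\quad\Longrightarrow\quad x-z/d\in\overline S .
\end{equation}
Put $w:=f^\flat-\pi$. Convexity and \eqref{bary} give $w\geq-16d(d+1)r^2$. Since $\nabla^2w\leq1$, we have $|\nabla w(x)|^2\leq2(w(x)-\min w)\leq32d^2r^2$. Hence
\begin{equation}\label{nearx}
-Cr^2\leq w\leq-r^2\qtq{and}|\nabla w|\lsm r\qtq{on}B(x,2r).
\end{equation}
Also $S\subset\{a<\pi\}$ and $\pi-a\lsm r^2+\eta^3$. As $A\geq\eta$, the diameter of $S$ is at most $1$.

\textbf{Step 3:} The section has large volume.

Let $\xi:=\nabla\pi$ and $\pi_0(y):=\pi(y+\xi)-\frac12|\xi|^2$. Then $\pi_0^\flat=\pi$ and $(\pi_0-f)(y)\leq(\pi-f^\flat)(y+\xi)$. For $\tilde f:=\max\{f,\pi_0\}$ it follows that
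$$
\tilde f^\flat\geq\max\{f^\flat,\pi\}\qtq{and}0\leq\mathcal I(\tilde f)-\mathcal I(f)\lsm\Lambda r^2|S| .
$$
In particular, $\tilde f$ is admissible. By \eqref{nearx}, $\theta_r*(\tilde f^\flat-f^\flat)\geq r^2$ on $B(x,r)$. Therefore
$$
3r^5\geq\int(v_{\tilde f}-v_f)\,d\nu\geq r^{2+\gamma}-C\Lambda r^2|S| .
$$
As $\gamma<2$, we conclude that $|S|\gtrsim r^\gamma/\Lambda$.

\textbf{Step 4:} The Hessian at $x$.

Let $y\in B(x,r)$ and $x+z\in\overline S$. Then $0\geq w(x+z)\geq w(y)+\nabla w(y)\cdot(x+z-y)$, so $\nabla w(y)\cdot z\leq Cr^2$ by \eqref{nearx}. In view of \eqref{bary}, even $|\nabla w(y)\cdot z|\lsm r^2$.

The matrix $H:=A+\nabla^2v(x)=\nabla^2(\theta_r*w)(x)$ satisfies $0\leq H\leq1$. For $x+z\in S$ we have
$$
|Hz|=\Bigl|\int\nabla\theta_r(x-y)\,\bigl(\nabla w(y)\cdot z\bigr)\,dy\Bigr|\lsm r\qtq{and}|z|\leq1 .
$$
Let $\lambda$ be the $(k+1)$-st largest eigenvalue of $H$. The last display gives $\lambda^{k+1}|S|\lsm r^{k+1}$. By Step 3, $\lambda^{k+1}\lsm\Lambda r^{k+1-\gamma}\leq\eta^3$. As $k\leq1$, we get $\lambda\leq\eta$, which proves (c).
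\end{proof}

\subsection{Random scales}
Let $j_0$ be a large integer and let $L:=24D+3$. For $j\geq j_0$ choose integers $n_j$ independently and uniformly from the blocks $[j^L+j,(j+1)^L)$. Set
$$
h_j:=2^{-n_j},\qquad\eta_j:=j^{-2},\qquad r_j:=\eta_j^D .
$$
Note that $h_j\leq2^{-j}h_{j-1}$. Independently, translate the dyadic grid by a uniformly distributed vector in $[0,1]^d$, as in \cite{NTV}. The cubes of side $h_j$ in this grid form \emph{layer $j$}.

At a fixed time, we say that layer $j$ is \emph{good for $x$} if the cube $\cube$ of that layer containing $x$ satisfies
\begin{equation}\label{good}
x\in\tfrac12\cube\qtq{and}\rho(B(x,r_jh_j))\geq r_j^\gamma\bigl(\rho(\cube)+h_j^\gamma\bigr).
\end{equation}

\begin{lem}\label{L:prob}
Suppose that $\rho(B(x,1))\leq1$ for all $x$, and that $\ell_*$ is sufficiently small in terms of $\delta$ and $j_0$. Then each point of the set $\mathcal C$ in Lemma~\ref{L:core} has a good layer with probability at least $1-\delta$.
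\end{lem}

\begin{proof}
Let $x\in\mathcal C$ have radius $\ell$, and put $\bar n:=\lfloor\log_2(1/\ell)\rfloor$. Below, $o(1)$ refers to $\bar n\to\infty$ with $\delta$ and $j_0$ fixed. The function $a(n):=-\log_2\rho(B(x,2^{-n}))$ is nondecreasing, and it obeys $a(0)\geq0$ and $a(\bar n)\leq(2s_c+o(1))\bar n$.

Let $n'$ be the largest integer in $[0,\bar n]$ with $a(n')\geq\gamma n'$. Then $n'\leq(2s_c/\gamma+o(1))\bar n$. With $n'':=\max\{n',\lceil\bar n/\log\bar n\rceil\}$ we have $\bar n-n''\sim\bar n$ and
\begin{equation}\label{slope}
a(\bar n)-a(n'')\leq a(\bar n)-\gamma n'\leq(2s_c+o(1))(\bar n-n'').
\end{equation}
Let $w:=\lceil\frac{2D}L\log_2\bar n\rceil$. If the $j$-th block meets $[n'',\bar n]$, then $(1-o(1))w\leq\log_2(1/r_j)\leq w$.

Fix $\gamma_0\in(2s_c,\gamma)$. We call an integer $n\in(n''+d,\bar n-w]$ \emph{useful} if
$$
a(n+w)-a(n-d)\leq\gamma_0w .
$$
The left sides sum to at most $(w+d)(a(\bar n)-a(n''))$. By \eqref{slope} and Chebyshev's inequality, there are $\gtrsim\bar n$ useful integers.

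Suppose $n_j=n$ is useful. We have $\cube\subset B(x,2^{d-n})$, and $a(n-d)<\gamma n$ because $n-d>n'$. So
$$
\rho(\cube)+h_j^\gamma\leq2^{1-a(n-d)}\leq2^{1+\gamma_0w-a(n+w)}\leq r_j^{-\gamma}\rho(B(x,r_jh_j)),
$$
which is the second condition in \eqref{good}.

Only $o(\bar n)$ integers below $\bar n$ lie in no block, and the relevant blocks have $O(\bar n^{1-1/L})$ elements. Hence $\sum_j\mathbb P(n_j\text{ is useful})\gtrsim\bar n^{1/L}$. Given the sequence $(n_j)$, the first condition in \eqref{good} depends only on the binary digits in places $n_j+1$ and $n_j+2$ of the coordinates of $x$ relative to the grid. These events are independent for different $j$, and each has probability $2^{-d}$. Thus the probability that no layer is good is at most $\exp(-c\bar n^{1/L})$.
\end{proof}

\subsection{The multiscale weight}

\begin{proof}[Proof of Proposition~\ref{P:virial} when $s_c\neq\frac12$]
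We take $j_0\geq1/\delta$ large in terms of $\delta$, and then $\ell_*$ as in Lemma~\ref{L:prob}. The random choices are fixed until the last step.

\textbf{Step 1:} Configurations.

A \emph{configuration} assigns a function $v_\cube\in C_c^\infty(\cube_0)$ to each cube of each layer, subject to the rule below. For a cube in layer $j$ with center $x_\cube$, put
$$
b_\cube(x):=h_j^2\,v_\cube\bigl(\tfrac{x-x_\cube}{h_j}\bigr).
$$
Let $A_j:=1+\sum\nabla^2b_\cube$, where the sum is over all layers up to $j$. Let $\epsilon_j:=C_1\sum_{i=j_0}^j\eta_i$, where $C_1\geq3$ is a large constant. Thus $A_{j_0-1}=1$, $\epsilon_{j_0-1}=0$, and $\epsilon_j\lsm\delta$.

For $\cube$ in layer $j$, let $A_\cube$ be obtained from $A_{j-1}(x_\cube)$ by moving each eigenvalue to the nearest point of $[\eta_j,1-\eta_j]$. We call $\cube$ \emph{frozen} if $\inf_\cube\tr A_{j-1}\leq k+d\epsilon_{j-1}$. The rule is that $v_\cube\in\mathcal F(A_\cube,\eta_j)$, and that $v_\cube=0$ if $\cube$ is frozen.

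By Lemma~\ref{L:cube}(a), the oscillation of $A_{j-1}$ on a cube of layer $j$ is $O(r_j^{-2}2^{-j})$, which is at most $\eta_j$. Write $A_j=(A_{j-1}-A_\cube)+(A_\cube+\nabla^2b_\cube)$. Induction on $j$ then gives
\begin{equation}\label{hess}
\|A_{j-1}-A_\cube\|\leq\epsilon_{j-1}+2\eta_j\ \text{ on }\cube,\qtq{and}-\epsilon_j\leq A_j\leq1+\epsilon_j .
\end{equation}
Consequently $b:=\sum b_\cube$ is bounded in $W^{2,\infty}$, and $A_j\to1+\nabla^2b$ weak-$*$ in $L^\infty$.

\textbf{Step 2:} The variational problem.

At time $t$, define the \emph{score} of a configuration to be
$$
\sum_j\ \sum_{\cube\text{ in layer }j}\int b_\cube\,\bigl(\rho(t)+h_j^{\gamma-d}\bigr)\,dx .
$$
By Lemma~\ref{L:cube}(a,b), each term is at most $h_j^2\rho(\cube)$, and these bounds are summable. Each $v_\cube$ has finitely many possible values, and the rule for $\cube$ involves only its ancestors. So the configurations form a compact set in the product topology, and the score is upper semicontinuous on it. Let $\Psi(t)$ be the maximal score and let $b^t$ be the weight of a maximizer. The zero configuration shows that $\Psi\geq0$. The set of configurations does not depend on time, so \eqref{W1} holds.

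Fix $t$ and a maximizer. Suppose $\cube$ lies in layer $j$ and is not frozen. We may replace $v_\cube$ by any $\tilde v\in\mathcal F(A_\cube,\eta_j)$ and assign $0$ to all descendants of $\cube$. The descendants contributed at most $\sum_{i>j}h_i^2\rho(\cube)\leq r_j^6h_j^2\rho(\cube)$ to the score. Hence
\begin{equation}\label{opt}
\int_\cube(\tilde v-v_\cube)\bigl(\tfrac{x-x_\cube}{h_j}\bigr)\,\bigl(\rho+h_j^{\gamma-d}\bigr)\,dx\leq r_j^6\bigl(\rho(\cube)+h_j^\gamma\bigr).
\end{equation}

\textbf{Step 3:} Points with a good layer.

Suppose layer $j$ is good for $x\in\cube$. We claim that $\tr A_j(x)\leq k+d\epsilon_j$. If $\cube$ is frozen, this follows from the bound on the oscillation of $A_{j-1}$. If not, rescale the measure $(\rho+h_j^{\gamma-d})\,dx$ on $\cube$ to a probability measure on $\cube_0$. Lemma~\ref{L:cube}(c) applies to it, by \eqref{good} and \eqref{opt}, and the claim follows from \eqref{hess}.

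By the claim, all later cubes containing $x$ are frozen. So $A_i(x)=A_j(x)$ for all $i\geq j$. Let $\mathcal B$ be the set of points with no good layer. We have shown that, almost everywhere,
\begin{equation}\label{hessb}-1-C\delta\leq\nabla^2b^t\leq C\delta,\qtq{and}-\Delta b^t\geq d-k-C\delta\ \text{ off }\mathcal B .
\end{equation}

\textbf{Step 4:} Active cubes.

We call $\cube$ \emph{active} if $v_\cube\neq0$. Let $p$ be the orthogonal projection of $u$ onto the affine functions in $L^2(\cube)$, and let $e_\cube:=\|u-p\|_{L^2(\cube)}$. Then
$$
\int_\cube|p|^2=\rho(\cube)-e_\cube^2\qtq{and}\int_\cube\bigl|\rho-|p|^2\bigr|\leq2e_\cube\,\rho(\cube)^{1/2}.
$$
For an active cube, take $\tilde v=0$ in \eqref{opt}, and apply Lemma~\ref{L:cube}(b) to $p$ and to a constant. This gives $(cr_j^5-r_j^6)(\rho(\cube)+h_j^\gamma)\leq3e_\cube\,\rho(\cube)^{1/2}$. Hence
\begin{equation}\label{active}
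\rho(\cube)+h_j^\gamma\lsm r_j^{-10}e_\cube^2\leq r_j^{-10}\rho(\cube).
\end{equation}

We first use this to verify \eqref{W2}. By \eqref{active}, an active cube has $\rho(\cube)\geq h_j^{\gamma'}$. Let $n:=\lfloor\gamma'n_j/d\rfloor$, and let $\cube'\supset\cube$ be the grid cube of side $2^{-n}$. On $\cube'$ we have $\mu_n\gtrsim2^{nd}\rho(\cube')\gtrsim1$. Therefore $\Gamma\gtrsim2^{-(1+\sigma)n}$ on $\cube$, and $\rho(\cube')\lsm\int_{\cube'}F(\mu_n)$. In particular, the active cubes of layer $j$ have total mass $O(2^{(2+\sigma)n}Y)$. Our choice of $\sigma$ ensures that $2^{(1+\sigma)n}h_j\leq h_j^c$. Thus
$$
\Psi\lsm\sum_jh_j^{2c}\,Y\qtq{and}|\nabla b^t|\lsm\sum_jh_j^c\,\Gamma,
$$
and \eqref{W2} holds for large $j_0$.

Next we bound the last term in $V(b^t)$. Split $u$ at frequency $1/h_j$, and apply the second-order Poincar\'e inequality to the low frequencies. Summing over layer $j$, this gives $\sum_\cube e_\cube^2\lsm\int\min\{h_j|\xi|,1\}^4|\hat u|^2\,d\xi$. Since $|\Delta^2b_\cube|\lsm r_j^{-2}h_j^{-2}$, the bound \eqref{active} yields
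\begin{equation}\label{bilap}
\Bigl|\int\Delta b^t\,\Delta\rho\Bigr|\lsm\Xi:=\sum_jr_j^{-12}\int\min\bigl\{h_j|\xi|,\tfrac1{h_j|\xi|}\bigr\}^2\,|\xi|^2|\hat u|^2\,d\xi .
\end{equation}

\textbf{Step 5:} Averaging.

By \eqref{hessb} and \eqref{bilap}, Lemma~\ref{L:reduce} applies with
$$
X:=\beta(d-k)P-4K-C\delta N-C\int_{\mathcal B}|u|^{\alpha+2}-C\Xi .
$$
This expression does not involve the maximizer, and it is jointly measurable in $t$ and the random choices. We may therefore take expectations in the conclusion of that lemma. The $j$-th block has $\sim j^{L-1}$ elements, so
$$
\mathbb E\,\Xi\lsm\sum_{j\geq j_0}j^{24D+1-L}K\lsm\delta K .
$$
For small $\eps(\delta)$, Lemmas~\ref{L:core} and~\ref{L:prob} and \eqref{small} give $\mathbb E\int_{\mathcal B}|u|^{\alpha+2}\lsm\delta N+C(\delta)Y$. The proposition follows.
\end{proof}

\section{Construction of the weights when $s_c=\frac12$}\label{S:half}

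At this exponent there is no room for $\gamma$. On the other hand, the equation is mass-critical on hyperplanes, so the marginals of $\rho$ detect concentration.

The next lemma is a variant of the construction in \cite[Section 2]{Yang}. The convex envelope, the logarithmic average, and the use of the maximal function are due to Yang. We need the weight to be small where the local mass is small, which is part (d), so we give a complete proof.

\begin{lem}\label{L:line}
Let $0<\kappa_1<\kappa_0$ and $\Lambda:=\log(\kappa_0/\kappa_1)$. To every nonnegative $g\in W^{2,1}(\R)$ with $\sqrt g\in H^1(\R)$ one can assign a number $\Phi(g)$ and a function $0\leq b\in W^{2,\infty}(\R)$ with the following properties.
\begin{enumerate}
\item[(a)] $0\leq\Phi(g)\leq\int bg$, and $\Phi(\tilde g)\geq\Phi(g)+\int b(\tilde g-g)$ for every such $\tilde g$.
\item[(b)] $|b''|\leq1$, and $b''=-1$ on $\{g>\kappa_0\}$.
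\item[(c)] $|\int b''g''|\lsm\Lambda^{-1}\|(\sqrt g)'\|_{L^2}^2$.
\item[(d)] If $G(y):=\int_{y-1}^{y+1}g\leq\kappa_1/4$ for all $y$, then $b^{1/2}+|b'|\lsm G/\kappa_1$.
\end{enumerate}
\end{lem}

\begin{proof}
\textbf{Step 1:} A single level.

For $\kappa>0$, choose $U_\kappa$ with $U_\kappa''=\kappa-g$. Let $W_\kappa\geq0$ be the difference between $U_\kappa$ and its convex envelope. Equivalently,
\begin{equation}\label{green}
W_\kappa(y)=\sup_{J\ni y}\int_J\mathcal G_J(y,y')\,(g(y')-\kappa)\,dy',
\end{equation}
where $\mathcal G_J$ is the Dirichlet Green function of $-\partial^2$ on the interval $J$. The open sets $O_\kappa:=\{W_\kappa>0\}$ decrease as $\kappa$ increases.

Off $O_\kappa$, the tangent line of $U_\kappa$ lies below $U_\kappa$; in particular $g\leq\kappa$ there. Each component $J=(y_0,y_1)$ of $O_\kappa$ is bounded. On it $W_\kappa''=\kappa-g$, and $W_\kappa=W_\kappa'=0$ at both endpoints. Hence $W_\kappa''=(\kappa-g)1_{O_\kappa}$ on $\R$, each component contains a point where $g>\kappa$, and
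\begin{equation}\label{moments}
\int_Jg=\kappa|J|,\qquad\int_J(y-y_0)g\,dy=\tfrac12\kappa|J|^2 .
\end{equation}

Let $b_\kappa:=\frac12(y-y_0)(y_1-y)$ on each component, and $b_\kappa:=0$ off $O_\kappa$. Then $\int W_\kappa=\int b_\kappa(g-\kappa)$. Using the components of $O_\kappa$ as competitors in \eqref{green} for $\tilde g$, we see that (a) holds for the pair $(\int W_\kappa,b_\kappa)$. Using them for another level $\lambda$ gives $W_\lambda\geq W_\kappa-(\lambda-\kappa)b_\kappa$. So for each $y$, the function $\kappa\mapsto W_\kappa(y)$ is convex, with derivative $-b_\kappa(y)$ almost everywhere.

\textbf{Step 2:} Averaging over levels.

Define
$$
b:=\frac1\Lambda\int_{\kappa_1}^{\kappa_0}\frac2\kappa\int_{\kappa/2}^\kappa b_\lambda\,d\lambda\,\frac{d\kappa}\kappa=\frac1\Lambda\int_{\kappa_1}^{\kappa_0}\frac2\kappa\bigl(W_{\kappa/2}-W_\kappa\bigr)\,\frac{d\kappa}\kappa,
$$
and let $\Phi(g)$ be the same average of $\int W_\lambda$. Then (a) holds. With $w_\kappa:=(1-g/\kappa)1_{\R\setminus O_\kappa}$ we have
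\begin{equation}\label{second}
\tfrac2\kappa\bigl(W_{\kappa/2}-W_\kappa\bigr)''=-1+2w_\kappa-w_{\kappa/2}.
\end{equation}
This equals $-1$ on $O_\kappa$, $1-2g/\kappa$ on $O_{\kappa/2}\setminus O_\kappa$, and $0$ elsewhere. Part (b) follows.

Under the hypothesis of (d), \eqref{moments} forces every component $J$ of $O_\lambda$, $\lambda\geq\kappa_1/2$, to have length at most $1$. Then $|J|\leq G(y)/\lambda$ for $y\in J$, which gives (d).

\textbf{Step 3:} Proof of (c).

Write $f:=\sqrt g$. By \eqref{second}, it suffices to show that
\begin{equation}\label{fisher}
\int_0^\infty\Bigl|\int w_\kappa g''\Bigr|\,\frac{d\kappa}\kappa\lsm\|f'\|_{L^2}^2 .
\end{equation}
Let $\mathcal M$ be the uncentered maximal function of $f'$; it is lower semicontinuous. Almost every $\kappa$ is a regular value of $g\in C^1$. For such $\kappa$ the set $\{g>\kappa\}$ has finitely many components, so $\overline{O_\kappa}$ is a finite union of disjoint compact intervals $J=[y_0,y_1]$. These intervals still satisfy \eqref{moments}. At an endpoint $y$ of $J$,
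$$
\bigl(1-\tfrac{g(y)}\kappa\bigr)|g'(y)|\leq4\bigl(\sqrt\kappa-f(y)\bigr)\mathcal M(y)\leq4|J|\,\mathcal M(y)^2,
$$
because $f$ exceeds $\sqrt\kappa$ somewhere in $J$. Integration by parts therefore gives
$$
\Bigl|\int w_\kappa g''\Bigr|\leq\frac1\kappa\int_{\{g\leq\kappa\}}|g'|^2+4\sum_J|J|\bigl(\mathcal M(y_0)^2+\mathcal M(y_1)^2\bigr).
$$
The first term contributes $4\|f'\|_{L^2}^2$ to \eqref{fisher}.

For the second, we bound from below the speed at which the endpoints move. Let $\lambda<\kappa$, and let $y>y_1$ lie outside $O_\lambda$. The tangent to $U_\lambda$ at $y$ lies below $U_\lambda$ at $y_0$. By \eqref{moments},
$$
0\leq\int_{y_0}^y(y'-y_0)(\lambda-g)\,dy'\leq\tfrac12\lambda(y-y_0)^2-\tfrac12\kappa|J|^2 .
$$
So $O_\lambda$ contains an interval of length $(\sqrt{\kappa/\lambda}-1)|J|$ adjoining $J$ on the right. By symmetry it contains one on the left. Letting $\lambda\uparrow\kappa$, we find for almost every $\kappa$ that
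$$
\sum_J|J|\bigl(\mathcal M(y_0)^2+\mathcal M(y_1)^2\bigr)\leq-2\kappa\,\frac d{d\kappa}\int_{O_\kappa}\mathcal M^2 .
$$
The integral of the right side against $d\kappa/\kappa$ is at most $2\int\mathcal M^2\lsm\|f'\|_{L^2}^2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:virial} when $s_c=\frac12$]
Fix $0\leq\omega\in C_c^\infty(\R^{d-1})$ with integral one. For $1\leq i\leq d$, write $x=(x_i,x')$. For $z\in\R^{d-1}$, set
$$
g_{i,z}(x_i):=\int\omega(x'-z)\rho(x)\,dx' .
$$
These functions lie in $W^{2,1}(\R)$, and $\sum_i\int\|(\sqrt{g_{i,z}})'\|_{L^2}^2\,dz\leq K$ by Cauchy--Schwarz. Apply Lemma~\ref{L:line} with $\kappa_0=\delta^{2+2/\alpha}$ and $\Lambda=1/\delta$, and call the resulting weights $b_{i,z}$. Define
$$
\Psi(t):=\sum_i\int\Phi(g_{i,z})\,dz\qtq{and}b^t(x):=\sum_i\int\omega(x'-z)\,b_{i,z}(x_i)\,dz .
$$
Part (a) of the lemma gives \eqref{W1}.

For small $\eps(\delta)$, part (d) applies by \eqref{small}. It shows that $b_{i,z}^{1/2}+|b_{i,z}'|\leq C(\delta)\mu(x)$ whenever $x'-z$ lies in the support of $\omega$. Moreover,
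\begin{equation}\label{cubic}
\int\mu^2\rho\lsm\int(\zeta*\mu^2)\rho=\int\mu^3\leq\|\mu\|_\infty^{3-q}\,Y .
\end{equation}
As $q<3$, this gives $\Psi\leq\delta Y$ once $\eps(\delta)$ is small. If $\partial\Omega\neq\emptyset$, then $d\geq3$ and $q<2$, so $|\nabla b^t|\leq C(\delta)\mu\leq\delta F'(\mu)\leq\delta\Gamma$. Thus \eqref{W2} holds. (This is the only place where we exclude a boundary for $(d,\alpha)=(2,4)$.)

Up to an error of size $C(\delta)\mu$, the matrix $-\nabla^2b^t$ is diagonal, with entries
$$
a_i(x):=-\int\omega(x'-z)\,b_{i,z}''(x_i)\,dz\in[-1,1].
$$
Let $\mathcal C$ be given by Lemma~\ref{L:core} with $\ell_*=\delta^2$. If $x\in\mathcal C$ and $\omega(x'-z)\geq\delta$, then $g_{i,z}(x_i)\gtrsim\delta^{1+2/\alpha}$, which exceeds $\kappa_0$. By (b), it follows that $a_i\geq1-C\delta$ almost everywhere on $\mathcal C$.

For fixed $i$ and $z$, integration by parts gives
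$$
\int\Delta(\omega b_{i,z})\,\Delta\rho=\int b_{i,z}''\,g_{i,z}''\,dx_i-\int b_{i,z}'\,\Delta\omega\,\partial_i\rho-\int\nabla(b_{i,z}\Delta\omega)\cdot\nabla\rho .
$$
Hence, by (c) and \eqref{cubic},
$$
\Bigl|\int\Delta b^t\,\Delta\rho\Bigr|\lsm\delta K+C(\delta)\int\mu|u||\nabla u|\lsm\delta K+C(\delta)Y .
$$
Collecting these bounds, and using Lemma~\ref{L:core} and \eqref{small}, we obtain
$$
V(b^t)\geq\beta dP-4K-C\delta N-C(\delta)Y .
$$
Since $k=0$, Lemma~\ref{L:reduce} completes the proof.
\end{proof}

\section{Proofs of Theorems~\ref{T:eps} and~\ref{T:main}}

\begin{proof}[Proof of Theorem~\ref{T:eps}]
By \eqref{scaling}, time translation, and time reversal, we may assume that $R=1$, $t_0=0$, $[0,1]\subset I$, and $\Omega$ is normalized. By approximation, at the cost of halving $\eps_0$, we may assume that $u$ is regular and nonzero. By \eqref{jensen}, $Y(0)\lsm\eps_0$.

By \eqref{super} we can choose $\lambda$ with $4<\lambda<\alpha(d-k)$. Then
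$$
\beta(d-k)P-4K=(\lambda-4)K+\tfrac{2(\alpha(d-k)-\lambda)}{\alpha+2}P-2\lambda E(u)\geq cN-CE(u)_+ .
$$
Let $\delta$ be small. Suppose that $Y\leq\eps(\delta)$ on $[0,\tau]$, where $\tau\leq\tau_0:=\min\{\delta,(\delta/C(\delta))^{1/2}\}$. Put $\bar Y:=E(u)_++\sup_{[0,\tau]}Y$. Proposition~\ref{P:virial} gives
\begin{equation}\label{average}
\int_0^\tau\varpi N\,dt\lsm\delta\bar Y .
\end{equation}
In particular, there is a time $s\in[\frac\tau4,\frac{3\tau}4]$ with
\begin{equation}\label{goodtime}
\tau^2K(s)\lsm\delta\bar Y .
\end{equation}

Now expand $Y^\pm$ about $s$. If $t\in[0,\tau]$ and $t'$ lies between $s$ and $t$, then $|t-t'|\leq3\varpi(t')$. Taylor's formula, Lemma~\ref{L:Y}, \eqref{average}, and \eqref{goodtime} therefore give
$$
Y^-(t)\leq Y^-(s)+C\delta^{1/2}\bar Y\qtq{and}Y^+(s)\leq Y^+(0)+C\delta^{1/2}\bar Y .
$$
Since $Y^\pm\sim Y$, it follows that $\bar Y\lsm\eps_0+\delta^{1/2}\bar Y$. We fix $\delta$ small enough to conclude that $\bar Y\lsm\eps_0$.

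If $\eps_0$ is small compared with $\eps(\delta)$, a continuity argument shows that we may take $\tau=\tau_0$. Then \eqref{goodtime} gives $K(s)+Y(s)\lsm\tau_0^{-2}\eps_0$. For small $\eps_0$, Lemma~\ref{L:persist} yields $K(t)\leq1$ for all $t\in I\cap[-1,1]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
With $z:=R|f(x)|^{\alpha/2}$ we can write
$$
\mathcal E(f,R)=\int|f|^{p_c}\min\bigl\{z^{-2s_c},\,z^{4q/\alpha-d}\bigr\}\,dx .
$$
Both $2s_c$ and $4q/\alpha-d$ are positive. By Fubini's theorem,
\begin{equation}\label{sum1}
\int_0^\infty\mathcal E(f,R)\,\frac{dR}R=C\|f\|_{L^{p_c}}^{p_c}.
\end{equation}
Next, split the integral in $x$ into the sets $\{2^n<|f|\leq2^{n+1}\}$ and use the subadditivity of $s\mapsto s^{2/p_c}$. With the Sobolev embedding into Lorentz spaces, this gives
\begin{equation}\label{sum2}
\int_0^\infty\mathcal E(f,R)^{2/p_c}\,\frac{dR}R\lsm\sum_{n\in\mathbb Z}4^n\bigl|\{|f|>2^n\}\bigr|^{2/p_c}\sim\|f\|_{L^{p_c,2}}^2\lsm\|f\|_{\dot H^{s_c}}^2 .
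\end{equation}

We may assume that $u\neq0$. Let
$$
R_0:=\min\bigl\{R_\Omega,\ \tfrac12|I|^{1/2},\ (\eps_0/E(u)_+)^{1/(2-2s_c)}\bigr\}\in(0,\infty].
$$
Theorem~\ref{T:eps} shows that $\mathcal E(u(t),R)>\eps_0$ whenever $K(t)^{-1/(2-2s_c)}<R<R_0$. By \eqref{sum1} and \eqref{sum2},
$$
\log\bigl(R_0^{2-2s_c}K(t)\bigr)\leq C\min\bigl\{\|u(t)\|_{L^{p_c}}^{p_c},\ \|u(t)\|_{\dot H^{s_c}}^2\bigr\}.
$$
This proves both forms of \eqref{apriori}.

Finally, suppose that $u$ blows up at time $T$. Then $\mathcal E(u(t),R)>\eps_0$ whenever $(T-t)^{1/2}<R<R_0$, since otherwise Theorem~\ref{T:eps} would bound $K$ on $[t,T)$. So the right side of the last display also bounds $\log(R_0^2/(T-t))$. This proves \eqref{rates}.
\end{proof}

\section{Proof of Proposition~\ref{P:threshold}}

Rescale with $R=\min\{1,R_\Omega\}$. This makes $\Omega$ normalized and multiplies the mass by a fixed factor. It does not affect the other two hypotheses. It suffices to derive a contradiction from $[0,1]\subset I$ when $M(u)$ is small. After decreasing $\eta$, we may assume that $u$ is regular.

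Recall that $6E(Q)=\|\nabla Q\|_{L^2}^2$. By Weinstein's sharp Gagliardo--Nirenberg inequality \cite{Wei}, a function with $M(u)K=6M(Q)E(Q)$ has $M(u)E(u)\geq M(Q)E(Q)$. Continuity therefore gives
$$
M(u)K(t)>6M(Q)E(Q)\qtq{for all}t\in I .
$$
Hence $6E(u)\leq(1-\eta)K$, and so
$$
3P-4K=2K-12E(u)\geq2\eta K .
$$
It follows that $3P-4K\gtrsim\eta N$.

Here $\beta(d-k)=3$, and $Y\lsm M(u)$ by \eqref{jensen}. If $M(u)$ is small, we may thus apply Proposition~\ref{P:virial} with $\tau=1$ and with $\delta$ a small multiple of $\eta$. We obtain
$$
M(u)^{-1}\lsm\int_0^1\varpi K\,dt\leq C(\eta)M(u),
$$
which fails when $M(u)$ is sufficiently small.\qed

\begin{thebibliography}{99}

\bibitem{BMR} Y. Bahri, Y. Martel, and P. Rapha\"el, \emph{Self-similar blow-up profiles for slightly supercritical nonlinear Schr\"odinger equations.} Ann. Henri Poincar\'e \textbf{22} (2021).

\bibitem{Caf} L. A. Caffarelli, \emph{Boundary regularity of maps with convex potentials. II.} Ann. of Math. \textbf{144} (1996).

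\bibitem{Caz} T. Cazenave, \emph{Semilinear Schr\"odinger equations.} Courant Lecture Notes \textbf{10}, Amer. Math. Soc., 2003.

\bibitem{DS} R. Donninger and B. Sch\"orkhuber, \emph{Self-similar blowup for the cubic Schr\"odinger equation.} arXiv:2406.16597.

\bibitem{DHR} T. Duyckaerts, J. Holmer, and S. Roudenko, \emph{Scattering for the non-radial 3D cubic nonlinear Schr\"odinger equation.} Math. Res. Lett. \textbf{15} (2008).

\bibitem{ESS} L. Escauriaza, G. Seregin, and V. \v Sver\'ak, \emph{$L_{3,\infty}$-solutions of Navier--Stokes equations and backward uniqueness.} Russian Math. Surveys \textbf{58} (2003).

\bibitem{Glassey} R. T. Glassey, \emph{On the blowing up of solutions to the Cauchy problem for nonlinear Schr\"odinger equations.} J. Math. Phys. \textbf{18} (1977).

\bibitem{Hed} L. I. Hedberg, \emph{On certain convolution inequalities.} Proc. Amer. Math. Soc. \textbf{36} (1972).

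\bibitem{HR} J. Holmer and S. Roudenko, \emph{Divergence of infinite-variance nonradial solutions to the 3d NLS equation.} arXiv:0906.0203.

\bibitem{Kato} T. Kato, \emph{On nonlinear Schr\"odinger equations.} Ann. Inst. H. Poincar\'e Phys. Th\'eor. \textbf{46} (1987).

\bibitem{KVZ} R. Killip, M. Visan, and X. Zhang, \emph{The focusing cubic NLS on exterior domains in three dimensions.} arXiv:1501.05062.

\bibitem{Lan} O. Landoulsi, \emph{On blow-up solutions to the nonlinear Schr\"odinger equation in the exterior of a convex obstacle.} arXiv:2012.13335.

\bibitem{Li} Z. Li, \emph{On stability of self-similar blowup for mass supercritical NLS.} arXiv:2304.02078.

\bibitem{LY} B. Liu and B. Yang, \emph{Finite-time blowup for focusing nonlinear Schr\"odinger equations with $0<s_c\le1/2$.} arXiv:2612.14554.

\bibitem{MRZ} R. J. McCann, C. Rankin, and K. S. Zhang, \emph{$C^{1,1}$ regularity for principal-agent problems.} Preprint, 2023.

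\bibitem{MR} F. Merle and P. Rapha\"el, \emph{Blow up of the critical norm for some radial $L^2$ super critical nonlinear Schr\"odinger equations.} Amer. J. Math. \textbf{130} (2008).

\bibitem{Mor} J.-J. Moreau, \emph{Proximit\'e et dualit\'e dans un espace hilbertien.} Bull. Soc. Math. France \textbf{93} (1965).

\bibitem{NTV} F. Nazarov, S. Treil, and A. Volberg, \emph{The $Tb$-theorem on non-homogeneous spaces.} Acta Math. \textbf{190} (2003).

\bibitem{Wei} M. I. Weinstein, \emph{Nonlinear Schr\"odinger equations and sharp interpolation estimates.} Comm. Math. Phys. \textbf{87} (1983).

\bibitem{Yang} B. Yang, \emph{Finite-time blowup for the 3D focusing cubic nonlinear Schr\"odinger equation.} arXiv:2611.40675.

\end{thebibliography}
\end{document}
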